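\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\top}
\newcommand{\eps}{\varepsilon}
\newcommand{\ts}{\theta^\star}
\newcommand{\deff}{\mathsf{d}_\lambda}
\newcommand{\Reg}{\textbf{[Reg($K,D,L$)]}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{M-Estimation Meets Marchenko--Pastur: Root-$n$ Inference in Nearly Linear Dimension with Complex Sketching and Debiasing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many covariates a regression can have before root-$n$ inference on a linear contrast becomes impossible, when the model may be wrong and the law of the covariates is unknown. For nonlinear M-estimators such as logistic regression, the theory of the plug-in estimator stops at dimension $\sqrt n$, and that of the jackknife at about $n^{2/3}$. We show that the threshold is $n/\log n$ for analytic losses and covariates whose leverage is of the order of the dimension, and we prove a matching lower bound. For least squares with sub-Gaussian covariates, the dimension may be proportional to $n$. Our estimator averages the solutions of randomly reweighted estimating equations. The weights are chosen so that the distortion in the Marchenko--Pastur equation vanishes identically, which forces them to be complex. The real parts of the solutions give the estimate, and the imaginary parts give its standard error. The guarantees are non-asymptotic. They also show that one round of averaging attains the centralized rate in distributed learning with a nearly linear number of machines.
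\end{abstract}

\section{Introduction}

Suppose we observe independent draws $z_i=(x_i,y_i)$, $i\le n$, from an unknown law $P$, with $x_i\in\R^d$, and wish to learn about
\begin{equation}\label{eq:problem}
\ts=\arg\min_{\theta\in\R^d}F(\theta),\qquad F(\theta)=\E\,\ell(y,x^\T\theta)+\frac\lambda2\|\theta\|^2 .
\end{equation}
Here $\lambda\ge0$ and $\ell(y,\cdot)$ is convex. Logistic regression, robust regression and least squares are the standard examples. We do not assume that the corresponding model is correct. Our goal is to estimate a contrast $c^\T\ts$, such as one coefficient, at the rate $n^{-1/2}$ and with a confidence interval, while $d$ grows with $n$.

\paragraph{The bias barrier:}
Write $\psi=\partial_t\ell(y,t)$ and $H=\nabla^2F(\ts)$. For a measure $\nu$ on observations, set
\begin{equation}\label{eq:Psi}
\Psi_\nu(\theta)=\int x\,\psi(y,x^\T\theta)\,d\nu+\lambda\theta,
\qquad \phi(z)=-H^{-1}\Psi_{\delta_z}(\ts).
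\end{equation}
The usual M-estimator is the root of $\Psi_\nu$ for the empirical measure. Its error is $n^{-1}\sum_i\phi(z_i)$ to first order, but it has a bias of order $d/n$, which takes over at $d\asymp\sqrt n$. Lin, Su, Mou, Ding and Wainwright \cite{LSMDW} showed that the jackknife restores root-$n$ inference up to about $d=n^{2/3}$. Yet $\ts$ can be estimated consistently in norm at much larger dimensions \cite{OB}. To our knowledge, the true limit of root-$n$ inference has remained open, even for logistic regression.

\paragraph{Debiased sketching with complex weights:}
We start from an idea that Romanov, Zhang and Pilanci \cite{RZP} developed for parallel optimization. Inverting a sketched Hessian creates a distortion described by the Marchenko--Pastur equation. They modify the sketched problem in advance so that the distortion cancels, and then average many coarse but nearly unbiased solutions. A sketch size proportional to the effective dimension is enough.

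A random sample is a sketch of the population, so one may try the same here. However, the distortion now differs between observations and depends on $\ts$. We therefore look for random weights $\omega$ that cancel it \emph{whatever its size}. As Section~\ref{sec:rmt} explains, this means
\begin{equation}\label{eq:moments}
\E\,\omega=1,\qquad \E\,\omega^k=0\quad(k\ge2).
\end{equation}
A bounded complex variable can satisfy \eqref{eq:moments}. Such weights turn out to remove the bias due to the nonlinearity of $\psi$ as well, to all orders.

Put $\Sigma_\lambda=\E xx^\T+\lambda I$, assumed invertible, and
\[
\|u\|_\lambda^2=u^*\Sigma_\lambda u,\qquad \|c\|_*^2=c^\T\Sigma_\lambda^{-1}c,\qquad \deff=\E\|x\|_*^2 .
\]
Thus $\deff$ is the effective dimension, equal to $d$ when $\lambda=0$. Our results depend on a bound $D$ for the \emph{leverage} $\|x\|_*^2$.

\begin{remark}
One has $D=O(d+\log n)$ for sub-Gaussian covariates, with no independence between coordinates. The same holds for very sparse designs, such as the indicators of $d$ balanced categories.
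\end{remark}

\paragraph{Outline and Contributions:}
\begin{itemize}
\item Section~\ref{sec:rmt} derives the weights from the Marchenko--Pastur equation and explains why they make the solution a martingale.
\item Section~\ref{sec:procedure} gives the procedure and its non-asymptotic guarantees. For analytic losses, every contrast is estimated at rate $n^{-1/2}$ once $n\ge CD\log n$. For sub-Gaussian least squares, $n\ge Cd$ suffices.
\item Section~\ref{sec:inference} proves asymptotic normality with the classical sandwich variance. The condition is $D\log n=o(n)$ for analytic losses, $D\log n=o(n^{1-1/r})$ if $\psi$ has $r\ge3$ bounded derivatives, and $d=o(n)$ for sub-Gaussian least squares. We then show that the sample size $D\log n$ cannot be improved, and give an application to distributed learning.
\end{itemize}

\subsection{Related Works}

M-estimation in growing dimension goes back to Huber \cite{Huber}; see also \cite{Portnoy,HS}. Exact asymptotics at $d\asymp n$ are available for Gaussian-like covariates \cite{EK,SC}, and use that structure to identify the bias. Without such structure, the best range we know for nonlinear problems is that of \cite{LSMDW}, which covers more general estimating equations and functionals than ours. For least squares, the range $d=o(n^{2/3})$ of \cite{CKR} was extended to $d\log^2n=o(n)$ in \cite{CK}, under weaker tail conditions than we impose.

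General bias reduction methods include higher-order influence functions \cite{Robins}, bootstrap chains \cite{Kolt} and Taylor corrections in Banach spaces \cite{KL,CK}. A norm-based Taylor expansion of \eqref{eq:problem} meets an obstacle: even for Gaussian data, $n^{-1}\sum_ix_i^{\otimes3}$ has unbounded operator norm once $d\gg n^{2/3}$. Inversion bias in linear sketching is studied in \cite{DLDM,RZP,NGDL,LS}.

Complex randomization has been used to cancel bias before. Imaginary noise corrects for Gaussian measurement error \cite{Stefanski}, and random roots of unity give low-bias estimates in data streams \cite{KNPW}. Our martingale is a jump analogue of a conformal martingale \cite{GS}. Estimating equations with real random weights are the generalized bootstrap \cite{CB}. The lower bound uses moment-matching priors, as in \cite{LNS,WY}.

\section{Debiasing from Weighted Samples and Random Matrix Theory}\label{sec:rmt}

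\paragraph{The weighted Marchenko--Pastur equation:}
Let $A=\lambda I+\frac1m\sum_{i\le m}\omega_ix_ix_i^\T$, and let $A_{-i}$ omit the $i$th term. The Sherman--Morrison formula gives
\[
I=\lambda A^{-1}+\frac1m\sum_{i\le m}\frac{\omega_i}{1+\omega_i\alpha_i}A_{-i}^{-1}x_ix_i^\T,
\qquad \alpha_i=\frac1mx_i^\T A_{-i}^{-1}x_i .
\]
Formally replacing each inverse by one deterministic matrix $B$ yields the Marchenko--Pastur equation
\[
B^{-1}=\lambda I+\E\Big[\frac{\omega}{1+\omega\alpha(x)}\,xx^\T\Big],\qquad \alpha(x)=\frac1mx^\T Bx .
\]
The inverse is debiased, in the sense that $B=\Sigma_\lambda^{-1}$, if the scalar factor averages to one. For Gaussian sketches $\alpha(x)$ is essentially the constant $\deff/m$, so $\omega=(1-\deff/m)^{-1}$ works. This is the correction that \cite{RZP} estimates from the sketch. We ask instead that $\E[\omega/(1+\omega\alpha)]=1$ for all small $\alpha$. Expanding in $\alpha$ gives \eqref{eq:moments}.

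\begin{lemma}\label{lem:weights}
Let $\pi$ be the law of $\omega=2e^{\mathrm i\varphi}$, where $\varphi$ has density proportional to $1+\cos\varphi$ on the circle. If $f$ is holomorphic on a neighborhood of $\{|w|\le2\}$, then
\[
\E f(\omega)=f(0)+f'(0).
\]
Moreover $\E\Im\omega=0$ and $\E(\Im\omega)^2=2$.
\end{lemma}
\begin{proof}
We have $\E e^{\mathrm i\varphi}=1/2$ and $\E e^{\mathrm ik\varphi}=0$ for $k\ge2$. Integrate the power series of $f$ term by term. The last claims follow from $\E\omega=1$, $\E\omega^2=0$ and $|\omega|=2$.
\end{proof}

\paragraph{From cancellation to a martingale:}
Let weighted observations arrive at the times $t_i$ of a Poisson process of rate $m$, while population mass is withdrawn at unit speed:
\[
\mu_t=(1-t)P+\frac1m\sum_{t_i\le t}\omega_i\delta_{z_i},\qquad 0\le t\le1 .
\]
The root of $\Psi_{\mu_t}$ starts at $\ts$ and ends at a function of the sample. Each arrival moves it by a holomorphic function of the new weight. By Lemma~\ref{lem:weights}, only the linear part of this function survives in expectation, and the withdrawal of $P$ cancels that part exactly. So the root is a martingale for as long as the problem stays regular. The proofs show that it does stay regular, using the martingale property itself to control the linear predictors.

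\section{A Complex Sketching and Debiasing Procedure}\label{sec:procedure}

The procedure uses a holomorphic version $\tilde\psi$ of $\psi$. For analytic losses this is $\psi$ itself. Let $\tilde\Psi_\nu$ be defined by \eqref{eq:Psi} with $\tilde\psi$ in place of $\psi$. A complex equation may have many roots, and we select one by following a Newton homotopy from the origin.

\begin{algorithm}[H]
\caption{(One debiased sketch)}\label{alg}
\begin{algorithmic}[1]
\State Set $m=n/2$ and draw $M\sim\mathrm{Poisson}(m)$. If $M>n$, return $0$.
\State Draw a uniformly random set $I$ of $M$ distinct indices, and independent weights $\omega_i\sim\pi$.
\State Set $\mu=\frac1m\sum_{i\in I}\omega_i\delta_{z_i}$ and $\hat\theta=0$.
\For{$k=1,\dots,n$}
\State Run Newton's method from $\hat\theta$ on the equation $\tilde\Psi_\mu(\theta)=(1-k/n)\tilde\Psi_\mu(0)$.
\State Replace $\hat\theta$ by the limit. If there is none, return $0$.
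\EndFor
\State \Return $\hat\theta\in\C^d$
\end{algorithmic}
\end{algorithm}

For least squares the loop reduces to one weighted linear solve. In general, on the event analyzed below, each Newton step shrinks the error by a factor of at most $2/3$. We run the algorithm $q$ times on the same data, with independent randomization, and report
\[
\bar\theta=\frac1q\sum_{k=1}^q\Re\hat\theta^{(k)},\qquad
\hat v=\frac{m}{2q}\sum_{k=1}^q\big(\Im c^\T\hat\theta^{(k)}\big)^2 .
\]
In the analysis, when $M>n$ we complete $\mu$ with fresh draws from $P$ and count the run as a failure. The pairs $(z_i,\omega_i)$ in one sketch then form a Poisson process of intensity $mP\otimes\pi$.

\subsection{Non-Asymptotic Guarantees}

\begin{definition}
Let $K,D\ge1$ and $L\ge\max\{2,\log n\}$. Assumption \Reg\ consists of the following.
\begin{enumerate}
\item $\psi(y,\cdot)$ is twice differentiable, with $|\psi'|,|\psi''|\le K$.
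\item For each $s\in[0,1]$ there is $\theta_s$ with $\nabla F(\theta_s)=(1-s)\nabla F(0)$. It satisfies $H_s:=\nabla^2F(\theta_s)\succeq\Sigma_\lambda/K$ and, almost surely, $|\psi(y,x^\T\theta_s)|\le K$.
\item $(\E\|x\|_*^{2L})^{1/L}\le D$.
\end{enumerate}
We write $\gamma=DL/n$.
\end{definition}

The path $\theta_s$ is the trajectory of the population Newton flow from $\theta_0=0$ to $\theta_1=\ts$.

\begin{definition}
An \emph{extension} of width $\rho\in(0,1]$ and error $\beta\in[0,n^{-1/2}]$ is a function $\tilde\psi(y,\cdot)$ that is holomorphic on $\{|\Im t|<\rho\}$ and has $|\tilde\psi'|,|\tilde\psi''|\le K$ there. On $\R$ it must be real, with $|\tilde\psi-\psi|\le\beta$ and $|\tilde\psi'-\psi'|\le\sqrt\gamma$. We call the loss \emph{analytic} if $\psi$ is its own extension, with $\rho=1/K$ and $\beta=0$.
\end{definition}

\begin{remark}
The logistic, pseudo-Huber, log-cosh and square losses are analytic. For unpenalized logistic regression, items 1 and 2 hold whenever the signal $\E(x^\T\ts)^2$ and the kurtosis of linear forms in $x$ are bounded (Lemma~\ref{lem:logistic}). Losses of finite smoothness have extensions by convolution (Lemma~\ref{lem:extension}).
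\end{remark}

Below, $C$ denotes constants that depend only on $K$, and auxiliary random vectors may live on an enlarged probability space. The first theorem is the main technical result. Proofs are in the appendix.

\begin{theorem}\label{thm:main}
Assume \Reg, and run Algorithm~\ref{alg} with an extension of width $\rho$ and error $\beta$. If $n\ge CDL/\rho^2$, there is a random vector $\zeta\in\C^d$ such that, with probability at least $1-e^{-L}$,
\begin{equation}\label{eq:expansion}
\big\|\hat\theta-\ts+H^{-1}\Psi_\mu(\ts)-\zeta\big\|_\lambda\le C\beta+e^{-L},
\end{equation}
and for all $c\in\R^d$,
\begin{equation}\label{eq:zeta}
\E\zeta=0,\qquad \E|c^\T\zeta|^2\le C\gamma\frac{\|c\|_*^2}{n},\qquad \E\|\zeta\|_\lambda^2\le C\gamma\frac{\deff}{n}.
\end{equation}
\end{theorem}

The ambient dimension does not appear. For least squares, the product $DL$ can be replaced by a sum.

\begin{theorem}\label{thm:ls}
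Let $\ell=(y-t)^2/2$ and $\lambda=0$. Assume $\|u^\T x\|_{\psi_2}\le K\|u\|_\lambda$ for all $u\in\R^d$, and $\E|y-x^\T\ts|^5\le K$. If $L\ge\log n$ and $n\ge C(d+L)$, then \eqref{eq:expansion} and \eqref{eq:zeta} hold with $\beta=0$ and $\gamma=(d+L)/n$.
\end{theorem}

One may take $L\asymp n$ here. The uncentered part of the error is then exponentially small, even when $d$ is a small fixed fraction of $n$. Averaging removes the extra variance caused by the weights.

\begin{theorem}\label{thm:average}
In the setting of Theorem~\ref{thm:main} or \ref{thm:ls}, there is a centered random vector $\xi\in\R^d$ such that, with probability at least $1-qe^{-L}$,
\[
\Big\|\bar\theta-\ts-\frac1n\sum_{i=1}^n\phi(z_i)-\xi\Big\|_\lambda\le C\beta+e^{-L}.
\]
It satisfies $\E(c^\T\xi)^2\le C(\gamma+1/q)\|c\|_*^2/n$ and $\E\|\xi\|_\lambda^2\le C(\gamma+1/q)\deff/n$.
\end{theorem}

In particular, $c^\T(\bar\theta-\ts)=O_P(\|c\|_*/\sqrt n)$ for analytic losses whenever $n\ge CD\log n$.

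\section{Inference Results and a Matching Lower Bound}\label{sec:inference}

Let $v=\E(c^\T\phi(z))^2$ be the sandwich variance.

\begin{theorem}\label{thm:clt}
Consider a sequence of problems with $n\to\infty$, $\lambda=0$, $K$ fixed, $L=2\log n$ and $v\ge\|c\|_*^2/K>0$. Let $q\to\infty$ with $q\le n$. Assume one of the following.
\begin{enumerate}
\item[(a)] \Reg\ holds, the loss is analytic, and $D\log n=o(n)$.
\item[(b)] \Reg\ holds, $|\psi^{(r)}|\le K$ for a fixed integer $r\ge3$, and $D\log n=o(n^{1-1/r})$. The algorithm uses the extension of Lemma~\ref{lem:extension}, with $\rho$ a large constant multiple of $\sqrt\gamma$.
\item[(c)] The loss and distribution are as in Theorem~\ref{thm:ls}, and $d=o(n)$.
\end{enumerate}
Then $\hat v/v\to1$ in probability, and
\[
\sqrt{n/\hat v}\;c^\T(\bar\theta-\ts)\ \Longrightarrow\ \mathcal N(0,1).
\]
\end{theorem}

The logarithm in (a) is needed, even when the model is correct and the law of $x$ is known.

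\begin{theorem}\label{thm:lower}
Let $x$ be uniform on the coordinate vectors of $\R^d$, and let $y$ follow the logistic model with $\|\ts\|_\infty\le\log3$. Take $\lambda=0$ and $c=(1,\dots,1)^\T/d$. Then $\|c\|_*=1$, and \Reg\ holds with $D=d$ and an absolute $K$. For every $a\in(0,1/2)$ there is $\eta>0$ such that, for large $d$ and $d\le n\le\eta d\log d$, every estimator $T$ satisfies
\[
\sup_{\ts}\Pr\big(|T-c^\T\ts|\ge n^{-a}\big)\ge\frac13 .
\]
\end{theorem}

Thus, for logistic regression under \Reg, root-$n$ estimation of all contrasts has sample threshold $n\asymp D\log n$.

\begin{remark}
The hard design is not sub-Gaussian. For nonlinear losses with sub-Gaussian covariates, we do not know whether the logarithm can be removed. We also prove no lower bound in case (b), and make no attempt to optimize constants.
\end{remark}

Bias also limits one-round distributed learning. With $k$ machines holding $n$ observations each, the guarantees of \cite{ZDW} in fixed dimension match the centralized rate for $k\lesssim n$, or for $k\lesssim n^2$ after a bias correction. For analytic losses, the next result allows exponentially many machines.

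\begin{corollary}
Assume \Reg\ with $L=2\log(kn)$, an analytic loss, and $n\ge CDL$. Let each of $k$ machines run Algorithm~\ref{alg} once on its own data, and let $\theta^{\rm avg}$ be the average of the real parts. With probability at least $0.99-1/(kn)$,
\[
\|\theta^{\rm avg}-\ts\|_\lambda\le C\sqrt{\deff/(kn)}+(kn)^{-2}.
\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:average} with $q=1$ on each machine. The vectors $n^{-1}\sum_i\phi(z_i)+\xi$ are independent and centered, with second moment at most $C\deff/n$. Use Markov's inequality for their average and a union bound for the failures.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:main}}

Newton's method is invariant under linear changes of coordinates. In all proofs of upper bounds we therefore assume $\Sigma_\lambda=I$. The penalty becomes a matrix $\Lambda\succeq0$ with $\E xx^\T+\Lambda=I$, and both norms become Euclidean. Set
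\[
\delta=e^{-L},\qquad R^2=e^{16}D,\qquad \eps=C_1\sqrt\gamma .
\]
We first choose $C_1$ large in terms of $K$. We then choose the constant in the hypothesis on $n$ so that $\eps/\rho$ is sufficiently small in terms of $K$. Until the last paragraph of this section, constants $C$ do not depend on $C_1$. Note that $D\le n\le1/\delta$ and $R^2/m\le C\gamma/L\le C\eps^2$.

Fix $s\in[0,1]$ and define
\begin{align*}
h_z(u)&=\tilde\psi(y,x^\T\theta_s+u)-(1-s)\tilde\psi(y,0),\\
G_\nu(\Delta)&=\int x\,h_z(x^\T\Delta)\,d\nu+\Lambda(\theta_s+\Delta),\qquad
J_\nu(\Delta)=\int h_z'(x^\T\Delta)\,xx^\T d\nu+\Lambda .
\end{align*}
Then $G_\nu(\Delta)=\tilde\Psi_\nu(\theta_s+\Delta)-(1-s)\tilde\Psi_\nu(0)$, and $J_\nu$ is its Jacobian. On $|u|<\rho$ we have $|h_z|\le5K$ and $|h_z'|,|h_z''|\le K$. The assumptions also give
\[
\|G_P(0)\|\le2\beta,\qquad \|J_P(0)-H_s\|\le\sqrt\gamma,\qquad \|H_s^{-1}\|\le K .
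\]

\subsection{Adding one observation}

Let $S$ be a finite set of observations with $\|x\|\le R$, and write $|\Delta|_S=\max_{z\in S}|x^\T\Delta|$. Thus $|\Delta|_S\le R\|\Delta\|$.

\begin{lemma}\label{lem:inverse}
Let $\nu$ be a complex measure on $S$ with $\|J_\nu(0)-H_s\|\le2\eps$ and $\|\int xx^\T d|\nu|\,\|\le5$. On $U=\{|\Delta|_S\le4\eps\}$ we have $\|J_\nu(\Delta)-H_s\|\le C\eps$, and $G_\nu$ has at most one root in $U$.

If some $\Delta$ satisfies $|\Delta|_S\le2\eps$ and $\|G_\nu(\Delta)\|\le\eps/(2KR)$, then this root exists and lies within $2K\|G_\nu(\Delta)\|$ of $\Delta$. Newton's method started at $\Delta$ converges to it.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, $\|\int a(z)xx^\T d\nu\|\le5\max_S|a|$ for every complex function $a$. Hence $\|J_\nu(\Delta)-J_\nu(0)\|\le20K\eps$ on $U$, which proves the first claim. For small $\eps$ it follows that $\|H_s^{-1}J_\nu-I\|\le1/4$ on $U$. So $\Delta'\mapsto\Delta'-H_s^{-1}G_\nu(\Delta')$ is $\frac14$-Lipschitz on the convex set $U$. This gives uniqueness.

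Put $b=2K\|G_\nu(\Delta)\|\le\eps/R$. The ball of radius $2b$ about $\Delta$ lies in $U$. The map above moves $\Delta$ by at most $b/2$, so it preserves the ball of radius $b$ and has a fixed point there. A Newton step multiplies the error by $J^{-1}(J-\bar J)$, where $J$ is the current Jacobian and $\bar J$ is its average on the segment to the root. This matrix has norm at most $\frac43\cdot\frac12=\frac23$. The iterates therefore stay in $U$ and converge.
\end{proof}

Call $(\nu,\Delta)$ \emph{regular} on $S$ if $\nu$ is a complex measure on $S$ and
\[
G_\nu(\Delta)=0,\qquad |\Delta|_S\le\eps,\qquad \|J_\nu(0)-H_s\|\le\eps,\qquad \Big\|\int xx^\T d|\nu|\Big\|\le4 .
\]
Let $Q$ be a probability measure on $S$ with $\|\int xx^\T dQ\|\le2$. Write $\E_Q$ for the average over $(z,\omega)\sim Q\otimes\pi$. For a vector function $f(z,\omega)$, put $\tn f^2=\sup_{\|u\|=1}\E_Q|u^*f|^2$.

\begin{lemma}\label{lem:jump}
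Let $(\nu,\Delta)$ be regular and $J=J_\nu(\Delta)$. For $z\in S$ and $|\omega|<3$, the map $G_{\nu+\omega\delta_z/m}$ has a unique root $\Delta+j(z,\omega)$ in $U$. With $j_0=-\frac\omega mH_s^{-1}x\,h_z(0)$, we have
\begin{gather}
m\,\E_Q\,j=-J^{-1}\int x\,h_z(x^\T\Delta)\,dQ,\label{eq:mean}\\
\|j\|\le C\|x\|/m,\qquad \|j-j_0\|\le C\eps\|x\|/m,\label{eq:pointwise}\\
\tn j\le C/m,\qquad \tn{j-j_0}\le C\eps/m .\label{eq:weak}
\end{gather}
\end{lemma}
\begin{proof}
Since $R^2/m\le C\eps^2$, the new measure satisfies the hypotheses of Lemma~\ref{lem:inverse}. Its residual at $\Delta$ is at most $15K\|x\|/m\le\eps/(2KR)$. So the root exists, lies in the interior of $U$, and satisfies the first bound in \eqref{eq:pointwise}. By uniqueness and the implicit function theorem, $j$ is holomorphic in $\omega$, with
\[
j(z,0)=0,\qquad \partial_\omega j(z,0)=-\tfrac1mJ^{-1}x\,h_z(x^\T\Delta).
\]
Lemma~\ref{lem:weights} now gives \eqref{eq:mean}.

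Let $g=G_\nu(\Delta+j)-Jj$ be the Taylor remainder. The equation for the new root reads
\begin{equation}\label{eq:root}
Jj+g+\tfrac\omega m\,x\,h_z(x^\T(\Delta+j))=0 .
\end{equation}
For a unit vector $u$,
\[
|u^*g|\le K\int|u^*x'|\,|x'^\T j|^2\,d|\nu|(z').
\]
Bounding one factor $|x'^\T j|$ by $CR^2/m$ gives $\|g\|\le C\eps\|x\|/m$. For $\tn g$ we need a better estimate. By Cauchy--Schwarz,
\[
|u^*g|^2\le K^2\int|x'^\T j|^2d|\nu|\ \int|u^*x'|^2|x'^\T j|^2d|\nu|
\le\frac{CR^2}{m^2}\int|u^*x'|^2|x'^\T j|^2d|\nu| .
\]
The measure $\nu$ does not depend on $(z,\omega)$, and $\E_Q|x'^\T j|^2\le R^2\tn j^2$ for each $z'\in S$. Therefore
\[
\tn g\le C\frac{R^2}{m}\tn j\le C\eps^2\tn j .
\]
By \eqref{eq:root}, $\tn j\le C\eps^2\tn j+C/m$, and hence $\tn j\le C/m$. Finally, rewrite \eqref{eq:root} as
\[
H_s(j-j_0)=(H_s-J)j-g-\tfrac\omega m\,x\,\big[h_z(x^\T(\Delta+j))-h_z(0)\big].
\]
Here $\|H_s-J\|\le C\eps$, and the bracket is at most $4K\eps$ in modulus. Both remaining bounds follow.
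\end{proof}

\subsection{Reduction to a finite population}

Let $Q$ be the empirical measure of $N=\lceil\delta^{-12}\rceil$ auxiliary independent draws from $P$, and let $S$ be its support. Markov's inequality gives $\Pr(\|x\|>R)\le\delta^{16}$. Since $\E\|x\|^4\le D^2$, each of
\[
\int xx^\T d(Q-P),\qquad J_Q(0)-J_P(0),\qquad G_Q(0)-G_P(0)
\]
has expected squared Frobenius norm at most $CD^2/N\le C\delta^{10}$. Hence, with probability $1-O(\delta^4)$, all points of $S$ have $\|x\|\le R$ and all three deviations are at most $\delta^2$. Call such a $Q$ \emph{good}.

Given $Q$, draw a Poisson process $(t_i,z_i,\omega_i)$ of intensity $m\,dt\otimes Q\otimes\pi$, with $t\in[0,1]$. The probability that some auxiliary draw is selected twice is at most $m^2/(2N)\le\delta^{10}$. Replacing repeats by fresh draws from $P$ gives a sample whose unconditional law is exactly that of the sketch. So we may couple the two samples to agree except with probability $\delta^{10}$.

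\subsection{The martingale}

Condition on a good $Q$, and set
\[
\mu_t=(1-t)Q+\frac1m\sum_{t_i\le t}\omega_i\delta_{z_i},\qquad
\bar\mu_t=(1-t)Q+\frac2m\sum_{t_i\le t}\delta_{z_i}\ \ge\ |\mu_t| .
\]
We have $\|G_Q(0)\|\le2\beta+\delta^2\le3/\sqrt n$ and $R/\sqrt n\le C\sqrt\gamma$. For large $C_1$, Lemma~\ref{lem:inverse} gives a root $\Delta_0$ of $G_Q$, and
\[
\|\Delta_0\|\le2K(2\beta+\delta^2),\qquad |\Delta_0|_S\le\eps/4,\qquad \|J_Q(0)-H_s\|\le\eps/4 .
\]
Continue it as a root $\Delta_t$ of $G_{\mu_t}$, using Lemma~\ref{lem:jump} at arrivals and the implicit function theorem between them. Stop at the first time $\tau$ at which
\begin{equation}\label{eq:stop}
|\Delta_t|_S\ge\eps,\quad\text{or}\quad \|J_{\mu_t}(0)-H_s\|\ge\eps,\quad\text{or}\quad \Big\|\int xx^\T d\bar\mu_t\Big\|\ge4 .
\end{equation}
Set $\tau=\infty$ if this does not happen by time $1$. For $t\le\tau\wedge1$, the pair $(\mu_{t-},\Delta_{t-})$ is regular. Let $j_t$ be its jump function from Lemma~\ref{lem:jump}, which is predictable. Between arrivals, differentiating $G_{\mu_t}(\Delta_t)=0$ and using \eqref{eq:mean} gives
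\[
\dot\Delta_t=J_{\mu_t}(\Delta_t)^{-1}\int x\,h_z(x^\T\Delta_t)\,dQ=-m\,\E_Q\,j_t .
\]
This velocity is bounded, so the construction continues up to $\tau\wedge1$. It is also exactly minus the rate of the compensator of the jumps. Thus $\Delta_{t\wedge\tau}-\Delta_0$ is the compensated Poisson sum of $j_t\mathbf 1_{t\le\tau}$, a martingale.

\begin{lemma}\label{lem:stop}
With probability $1-O(\delta^4)$, we have $\tau=\infty$ and there are at most $n$ arrivals.
\end{lemma}
\begin{proof}
Fix $z'\in S$. By \eqref{eq:pointwise}, the martingale $x'^\T(\Delta_{t\wedge\tau}-\Delta_0)$ has jumps at most $CR^2/m$. By \eqref{eq:weak}, its predictable variance is also at most $CR^2/m\le C\gamma/L$. Apply Lemma~\ref{lem:bernstein}(i) to its real and imaginary parts at level $\eps/4$. A union bound shows that the first condition in \eqref{eq:stop} is met by time $\tau\wedge1$ with probability at most $4N\exp(-C_1^2L/C)\le\delta^4$.

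Let $M_t$ count arrivals. By the same inequality, $\sup_t|M_t/m-t|\le\eps/(16K)$ except with probability $\delta^4$. In particular $M_1\le n$.

The marks, in order of arrival, are i.i.d. Let $B_i$ be any one of
\[
(\Re\omega_i)h'_{z_i}(0)x_ix_i^\T,\qquad (\Im\omega_i)h'_{z_i}(0)x_ix_i^\T,\qquad 2x_ix_i^\T .
\]
These real symmetric matrices act on a fixed space of dimension at most $N$. Lemma~\ref{lem:bernstein}(ii) applies to $m^{-1}\sum_{i\le k}(B_i-\E_QB_i)$, for each $k\le n$, with both parameters at most $CR^2/m$. All these sums have norm at most $\eps/16$, except with probability $6nN\exp(-C_1^2L/C)\le\delta^4$.

On these events, for every $t$,
\[
\|J_{\mu_t}(0)-J_Q(0)\|\le\eps/4,\qquad \Big\|\int xx^\T d\bar\mu_t\Big\|\le(2+\eps)(1+\delta^2)+\eps<4 .
\]
This excludes the other two conditions in \eqref{eq:stop}.
\end{proof}

Now take $s=1$. Let $\zeta$ be the compensated Poisson sum of $(j_t-j_0)\mathbf 1_{t\le\tau}$ over $[0,1]$, and put $\zeta=0$ if $Q$ is not good. It is centered. By the isometry for compensated sums and Lemma~\ref{lem:jump},
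\[
\E|c^\T\zeta|^2\le\frac{C\eps^2\|c\|^2}{m},\qquad
\E\|\zeta\|^2\le\frac{C\eps^2}{m}\,\E\int\|x\|^2dQ=\frac{C\eps^2\deff}{m}.
\]
The compensated sum of $j_0$ over $[0,1]$ is $-H^{-1}(G_{\mu_1}(0)-G_Q(0))$. On the event of Lemma~\ref{lem:stop}, when the coupling succeeds, we have $\mu_1=\mu$ and
\[
\Delta_1+H^{-1}\tilde\Psi_\mu(\ts)-\zeta=\Delta_0+H^{-1}G_Q(0).
\]
On this event $|\mu|$ has mass at most $4$, so Cauchy--Schwarz gives $\|\tilde\Psi_\mu(\ts)-\Psi_\mu(\ts)\|\le4\beta$. Therefore
\begin{equation}\label{eq:terminal}
\|\Delta_1+H^{-1}\Psi_\mu(\ts)-\zeta\|\le C(\beta+\delta^2).
\end{equation}

\subsection{The algorithm finds this root}

Apply Lemma~\ref{lem:stop} for each $s\in\{0,1/n,\dots,1\}$. With probability $1-O(n\delta^4)$, the sketch has $M\le n$, its support $S'$ has $\|x\|\le R$, and for each such $s$ there is $\hat\theta_s$ with $(\mu,\hat\theta_s-\theta_s)$ regular on $S'$. By Lemma~\ref{lem:inverse} these points are unique. In particular $\hat\theta_0=0$ and $\hat\theta_1=\ts+\Delta_1$.

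By convexity and the implicit function theorem, $\theta_s$ is a differentiable path, with $\|\dot\theta_s\|=\|H_s^{-1}\nabla F(0)\|\le K^2$. For $s'=s+1/n$ this gives
\[
|\hat\theta_s-\theta_{s'}|_{S'}\le\eps+RK^2/n\le2\eps .
\]
The residual of $\hat\theta_s$ in the equation for $s'$ is $\tilde\Psi_\mu(0)/n$. Its norm is at most $CR/n\le\eps/(2KR)$. By Lemma~\ref{lem:inverse}, Newton's method started at $\hat\theta_s$ converges to $\hat\theta_{s'}$. By induction, the algorithm returns $\hat\theta_1$.

Since $n\le1/\delta$ and $n$ exceeds a large constant, the total failure probability and the term $C\delta^2$ in \eqref{eq:terminal} are both at most $\delta$. Substituting $\eps^2=C_1^2\gamma$ completes the proof. \qed

\section{Proof of Theorem~\ref{thm:ls}}

Put $e=y-x^\T\ts$, $\delta=e^{-L}$ and $\eps=C_1\sqrt\gamma$, where now $\gamma=(d+L)/n$. By sub-Gaussianity, $\Pr(\|x\|>R)\le\delta^8$ for some $R^2\le C(d+L)$. Let $Q$ be the restriction of $P$ to $\{\|x\|\le R\}$, without renormalizing. Since $\E xe=0$, H\"older's inequality gives
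\[
\Big\|\int xx^\T dQ-I\Big\|+\Big\|\int xe\,dQ\Big\|\le C\delta^4 .
\]
Give the points of the sketch independent uniform arrival times, and discard those with $\|x\|>R$. Except with probability $m\delta^8$, none is discarded. Define $\mu_t$ from $Q$ and the remaining points as before, and set
\[
A_t=\int xx^\T d\mu_t,\qquad b_t=\int xe\,d\mu_t,\qquad \Delta_t=A_t^{-1}b_t .
\]
Stop at the first time $\tau$ with $\|A_t-I\|\ge\eps$. Apply Lemma~\ref{lem:bernstein}(iii) to the partial sums of the sketch with weights $\Re\omega_i$ and $\Im\omega_i$, and part (i) to the number of arrivals. As in Lemma~\ref{lem:stop}, we get $\tau=\infty$ and $M\le n$ with probability $1-O(\delta^4)$.

For $t\le\tau$, write $A=A_{t-}$, $\Delta=\Delta_{t-}$ and $\alpha=x^\T A^{-1}x/m$. Then $|\alpha|\le C\gamma<1/4$. By Sherman--Morrison, an arrival causes the jump
\[
j_t=\frac{\omega}{1+\omega\alpha}\cdot\frac{A^{-1}x\,(e-x^\T\Delta)}{m}.
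\]
The first factor has mean one by Lemma~\ref{lem:weights}. Between arrivals, $\dot\Delta=-A^{-1}\int x(e-x^\T\Delta)\,dQ$. Hence $\Delta_{t\wedge\tau}-\Delta_0$ is again the compensated sum of its jumps.

The process $b_t$ is a martingale with
\[
\E\|b_t\|^2\le C\delta^8+\frac4m\E\|x\|^2e^2\le Cd/m,
\]
and $\|\Delta_{t-}\|\le2\|b_{t-}\|$ for $t\le\tau$. Let $j_0=\omega xe/m$. The fourth-moment bounds on $e$ and on linear forms in $x$ give
\[
\int|c^\T(j_t-j_0)|^2\,dQ\,d\pi\le\frac{C\|c\|^2}{m^2}\big(\eps^2+\|\Delta_{t-}\|^2\big).
\]
So the compensated sum $\zeta$ of $(j_t-j_0)\mathbf 1_{t\le\tau}$ satisfies \eqref{eq:zeta}; the last bound there follows by summing over coordinates. On the successful event, $\Psi_\mu(\ts)=-b_1$ and
\[
\hat\theta-\ts-b_1-\zeta=\Delta_0-b_0 .
\]
The right side has norm at most $C\delta^4\le\delta$. \qed

\section{Proofs of Theorems~\ref{thm:average} and \ref{thm:clt}}

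\begin{proof}[Proof of Theorem~\ref{thm:average}]
Theorems~\ref{thm:main} and \ref{thm:ls} provide a joint law for a sketch and its vector $\zeta$. For each run $k$, draw $\zeta_k$ from the conditional law given the $k$th sketch. Put
\[
V_k=-H^{-1}\Psi_{\mu^{(k)}}(\ts),\qquad \bar\phi=\frac1n\sum_{i=1}^n\phi(z_i),\qquad \kappa=\frac{\E(M-n)_+}{m}.
\]
Since $(M-2m)_+\le(M-m)^2/(4m)$, we have $\kappa\le1/n$. Given the data, the $V_k$ are i.i.d.\ with mean $(1-\kappa)\bar\phi$. Unconditionally each is a compensated Poisson sum, so $\E|c^\T V_k|^2\le C\|c\|^2/m$ and $\E\|V_k\|^2\le C\deff/m$. Define
\[
\xi=\frac1q\sum_k\Re\big(V_k-(1-\kappa)\bar\phi\big)-\kappa\bar\phi+\frac1q\sum_k\Re\zeta_k .
\]
All three terms are centered. Conditional independence gives the factor $1/q$ in the second moments of the first. The second has a factor $\kappa^2\le\gamma$. The third is bounded by Jensen's inequality and \eqref{eq:zeta}. Average the real parts in \eqref{eq:expansion} and take a union bound.
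\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Normalize $\|c\|=1$. In each case $\gamma\to0$ and $\beta=o(n^{-1/2})$. In case (b) this follows from Lemma~\ref{lem:extension}, after enlarging $K$: the error is $O(\gamma^{r/2})=o(n^{-1/2})$, and the error in the derivative is $O(\gamma^{(r-1)/2})=o(\sqrt\gamma)$. By Theorem~\ref{thm:average},
\[
\sqrt n\,c^\T(\bar\theta-\ts)=\sqrt n\,c^\T\bar\phi+o_P(1).
\]

We claim that $\E(c^\T\phi)^4=o(n)$. In case (c) this moment is bounded, by H\"older's inequality. In the other cases, for unit $u$, splitting at $\|x\|^2=e^2D$ gives
\[
\E(u^\T x)^4\le e^2D+D^2e^{-2(L-2)}\le CD .
\]
The claim follows because $\psi(y,x^\T\ts)$ and $H^{-1}$ are bounded. Lyapunov's theorem now gives $\sqrt{n/v}\,c^\T\bar\phi\Rightarrow\mathcal N(0,1)$.

Let $Y_k=\frac m2(\Im c^\T V_k)^2$. By Lemma~\ref{lem:weights} and the claim,
\[
\E[Y_k\mid\text{data}]=\frac{1-\kappa}{n}\sum_i(c^\T\phi(z_i))^2+\kappa v=v+o_P(1).
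\]
The fourth moment of a compound Poisson sum gives $\E Y_k^2\le C(v^2+\E(c^\T\phi)^4/m)=O(1)$. The $Y_k$ are conditionally independent, so their average is $v+o_P(1)$. Finally, \eqref{eq:expansion}, \eqref{eq:zeta} and the triangle inequality in $\R^q$ show that
\[
\Big|\sqrt{\hat v}-\Big(\frac1q\sum_kY_k\Big)^{1/2}\Big|
\le\Big(\frac m{2q}\sum_k|c^\T\zeta_k|^2\Big)^{1/2}+o_P(1)=o_P(1).
\]
Slutsky's lemma completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

Let $w_j\in[1/4,3/4]$ be the success probability in category $j$. Along the Newton path it becomes $sw_j+(1-s)/2$, which stays in the same interval. Since $\Sigma_\lambda=I/d$, the assertions about $\|c\|_*$ and \Reg\ follow.

Let $p$ be the largest even integer at most $\frac a4\log d$, and put $h=1/(2(p+1))$. Let $\Pi_0$ give mass $2^{-p}\binom{p+1}{i}$ to $1/4+ih$ for even $i\in\{0,\dots,p+1\}$. Define $\Pi_1$ in the same way with odd $i$. Integration against $\Pi_1-\Pi_0$ is $2^{-p}$ times a finite difference of order $p+1$. So the two laws agree on polynomials of degree at most $p$.

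For $f(w)=\log(w/(1-w))$, we have
\[
f^{(p+1)}(w)=p!\,\big(w^{-p-1}+(1-w)^{-p-1}\big)\ge p!\,2^{p+2}.
\]
By the mean value theorem for finite differences, when $p\ge2$,
\[
g:=\int f\,d(\Pi_1-\Pi_0)\ge\frac{2^{1-p}p!}{(p+1)^{p+1}}\ge\frac{2^{1-p}e^{-p-1}}{p+1}\ge e^{-3p}\ge d^{-3a/4}.
\]

Draw the $w_j$ independently, either all from $\Pi_0$ or all from $\Pi_1$. Under each prior, $c^\T\ts=d^{-1}\sum_jf(w_j)$ has variance at most $(\log3)^2/d$. It therefore lies within $g/4$ of its mean with probability $1-o(1)$, and the two means differ by $g$.

Given the covariates, the likelihood of the labels in a category is a polynomial in $w_j$ whose degree is the number of observations there. The two mixtures thus agree unless some category is seen more than $p$ times. For large $d$, that event has probability at most
\[
d\Big(\frac{en}{d(p+1)}\Big)^{p+1}\le d\,(5e\eta/a)^{(a/5)\log d},
\]
which is $o(1)$ if $\eta$ is small in terms of $a$.

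Hence the two error probabilities of any test sum to at least $1-o(1)$. Apply this to the test that compares $T$ with the midpoint of the two means. Under one of the priors, $|T-c^\T\ts|\ge g/4\ge n^{-a}$ with probability at least $1/2-o(1)$. \qed

\section{Auxiliary Technical Results}

\begin{lemma}[Bernstein inequalities]\label{lem:bernstein}
Let $a>0$ and $\mathsf p=\exp(-a^2/(2(v+ab)))$.
\begin{enumerate}
\item[(i)] A real compensated Poisson sum $X_t$ with predictable integrand, jumps at most $b$ in modulus and predictable variance at most $v$ satisfies $\Pr(\sup_t|X_t|\ge a)\le2\mathsf p$.
\item[(ii)] If $X_i$ are independent centered symmetric $N\times N$ matrices with $\|X_i\|\le b$ and $\|\sum_i\E X_i^2\|\le v$, then $\Pr(\|\sum_iX_i\|\ge a)\le2N\mathsf p$.
\item[(iii)] Let $(a_i,x_i)\in[-2,2]\times\R^d$ be i.i.d., with $\|u^\T x_i\|_{\psi_2}\le K$ for unit $u$. With probability at least $1-e^{-5L}$,
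\[
\Big\|\sum_{i\le k}\big(a_ix_ix_i^\T-\E a_ix_ix_i^\T\big)\Big\|\le C\big(\sqrt{k(d+L)}+d+L\big).
\]
\end{enumerate}
\end{lemma}
For (i) see \cite{vdG}, and for (ii) see \cite[Theorem 6.6.1]{Tropp}. Part (iii) follows from the scalar sub-exponential Bernstein inequality and a union bound over a $\frac14$-net of the sphere of size at most $9^d$; see \cite[Section 4.6]{Ver}.

\begin{lemma}\label{lem:extension}
Suppose $|\psi'|,|\psi''|,|\psi^{(r)}|\le K$. For each $\rho\in(0,1]$ there is an entire $\tilde\psi$, real on $\R$, with $|\tilde\psi'|,|\tilde\psi''|\le C_rK$ on $\{|\Im t|<\rho\}$. On $\R$ it satisfies $|\tilde\psi-\psi|\le C_rK\rho^r$ and $|\tilde\psi'-\psi'|\le C_rK\rho^{r-1}$.
\end{lemma}
\begin{proof}
Let $\chi$ have a smooth, real, even, compactly supported Fourier transform equal to one near zero. Then $\chi$ is entire and decays rapidly, uniformly on $\{|\Im u|\le1\}$. Its integral is one and its other moments vanish. Put $\tilde\psi=\psi*\rho^{-1}\chi(\cdot/\rho)$. For real $t,w$ and $k=0,1,2$,
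\[
\tilde\psi^{(k)}(t+\mathrm iw)=\int\psi^{(k)}(t-\rho u)\,\chi(u+\mathrm iw/\rho)\,du .
\]
This gives the bounds on the strip. Taylor's formula at $w=0$ gives the approximation bounds.
\end{proof}

\begin{lemma}\label{lem:logistic}
Let $\ell=\log(1+e^t)-yt$, with $y\in[0,1]$ and $\lambda=0$. Suppose $\|\ts\|_\lambda\le B$ and $\E(u^\T x)^4\le B\|u\|_\lambda^4$ for all $u$. Then items 1 and 2 of \Reg\ hold with $K$ depending only on $B$.
\end{lemma}
\begin{proof}
The bounds on $\psi$ and its derivatives are immediate. Up to a constant, $F(\theta)=\Gamma(\theta)-b^\T\theta$, where $\Gamma(\theta)=\E\log\cosh(x^\T\theta/2)$ and $b=\E(y-\frac12)x$. H\"older's inequality gives
\[
\frac{\|\theta\|}{2\sqrt B}-\log2\le\Gamma(\theta)\le\frac{\|\theta\|}2 .
\]
For $s<1$ the function $sF+(1-s)\Gamma$ is coercive, and its minimizer is $\theta_s$. Differentiating $\nabla\Gamma(\theta_s)=sb$ gives $\frac d{ds}\Gamma(\theta_s)=s\,b^\T H_s^{-1}b\ge0$. Thus $\Gamma(\theta_s)\le\Gamma(\ts)\le B/2$, and $\|\theta_s\|$ is bounded in terms of $B$.

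Choose $T=T(B)$ with $\Pr(|x^\T\theta_s|>T)\le1/(4B)$. By Cauchy--Schwarz, $\E[(u^\T x)^2\mathbf 1_{|x^\T\theta_s|\le T}]\ge1/2$ for unit $u$. Therefore $H_s\succeq I/(8\cosh^2(T/2))$.
\end{proof}

\end{document}
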